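# Every braid is realized in the planar N-body problem, for an open set of masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge3$ we exhibit an open set of masses for which every free homotopy class of the planar Newtonian $N$-body problem contains a collision-free periodic solution. For the same masses, every class modulo rotations is realized at zero angular momentum. Previously, all classes were known to be realized only for $N=3$, modulo rotations, and at nonzero angular momentum. The solutions are obtained from regularized collision orbits of a time-periodic restricted problem.

## 1. Introduction

Consider the equations
$$\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad q_1,\dots,q_N\in\mathbb C,$$
with the centre of mass at the origin. Suppose a collision-free solution satisfies
$$q_j(t+\mathcal T)=e^{i\vartheta}q_{\omega(j)}(t)$$
for a permutation $\omega$ and some $\vartheta\in\mathbb R$. We say that it *realizes* the braid traced by $e^{-i\vartheta t/\mathcal T}q(t)$, $0\le t\le\mathcal T$, up to free homotopy. For $\omega=\mathrm{id}$ and $\vartheta=0$, this is a periodic solution in a given free homotopy class of the configuration space.

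"Is every braid realized?" is the third of Montgomery's four open questions on the $N$-body problem [11]. For $N=3$ it was asked by Wu-Yi Hsiang in 1996; see [10].

**Previous results.**

- Moeckel and Montgomery [8] realized every class modulo rotations for $N=3$, equal or nearly equal masses, and small *nonzero* angular momentum. Their solutions are periodic modulo rotation. They state that the case of zero angular momentum remains open. See also the 2026 discussion [12].
- For $N\ge4$, special families of braids are known. They come, for example, from Yu's choreographies [13, 7] and from cabling [5]. Kajihara, Kin and Shibayama [7] describe the question as wide open for $N\ge4$.
- For strong-force potentials, which exclude Newton's, Montgomery [9] realized almost all classes.

**Theorem.** *Let $N\ge3$ and $K\ge1$. For every sufficiently small $\mu>0$ there is $\varepsilon_0>0$ with the following property. Suppose that*
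$$m_1=1-\mu,\qquad m_2=\mu,\qquad 0<m_j<\varepsilon_0,\qquad m_i/m_j\le K\qquad(i,j\ge3).$$
*Then there is $J_0>0$ such that, for every braid $\beta$ on $N$ strands whose permutation preserves the masses, the following hold at energy $-m_1m_2/2$.*

*(a) For every $|J|\le J_0$, in particular for $J=0$, the braid $\beta$ is realized by a collision-free solution with angular momentum $J$.*

*(b) The braid $\beta$ is realized by a collision-free solution with $\vartheta=0$.*

The masses do not depend on $\beta$, and all pure braids are included. The number $\varepsilon_0$ can be taken locally constant in $\mu$. Since the total mass can be rescaled, the admissible masses contain an open set.

The theorem answers the braid question for every $N$ on an open set of masses, as [8] does for $N=3$. Part (a) with $J=0$ and, to our knowledge, part (b) are new even for $N=3$. We do not treat arbitrary masses. In particular, the case of $N$ equal masses is not settled here.

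**Method.** Our treatment of collisions resembles the regularization of Barutello, Ortega and Verzini [1], which Frauenfelder and Weber [6] developed for systems such as the elliptic restricted problem. There one takes a complex square root and makes physical time an integral depending on the unknown path. Collision orbits of a time-dependent problem then become regular solutions of a non-local equation. We use the classical, local Levi-Civita regularization in Sections 2 and 7. The braid is controlled by the side on which each collision is resolved.

We call the bodies the sun, the planet, and $n=N-2$ comets. The sun and planet are the *primaries*. They move almost on a line. The comets wait far away and visit the planet one at a time.

Shadowing of collision chains goes back to Poincaré's second species solutions; see [2, 3, 4]. We prove the version we need. The use of long, nearly parabolic excursions goes back to Sitnikov, Alekseev and Moser. As in [8], our orbits trace long words that cancel to the desired one.

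**Conventions.** Write $\langle x,y\rangle=\operatorname{Re}\bar xy$ and $x\times y=\operatorname{Im}\bar xy$. A *period* is a time $2\pi$. The constants are chosen in the order
$$p_*,\quad\text{visit types},\quad R,\quad L,\quad\mu,\quad h,\quad\varepsilon_0.$$
Each depends only on $N$, $K$ and the earlier choices.

## 2. Passing the planet

Let the relative position of the primaries be the Kepler motion
$$Q_G=e+\cos\tau+iG\sin\tau,\qquad t=\tau+e\sin\tau,\qquad e=\sqrt{1-G^2}.$$
It has period $2\pi$ and small angular momentum $G$. For $G=0$ it is the collision orbit $r(t)=1+\cos\tau$, with apocentres at the times $2\pi\mathbb Z$ and collisions at the times $\pi+2\pi\mathbb Z$.

A massless comet obeys
$$\ddot x=-(1-\mu)\frac{x+\mu Q_G}{|x+\mu Q_G|^3}-\mu\frac{\xi}{|\xi|^3},\qquad \xi=x-(1-\mu)Q_G. \tag{1}$$
With $\tau$ as independent variable, the system for $(x,\dot x)$ is smooth in all variables and parameters while the comet avoids the primaries. Near the planet, at times near $2\pi\mathbb Z$, it has the form
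$$\ddot\xi=-\mu\xi/|\xi|^3+f(\xi,t,\mu,G),\qquad f\text{ smooth}. \tag{2}$$

An *encounter datum* is a triple $\mathbf d=(t_0,u^-,u^+)$ with $t_0$ near $2\pi\mathbb Z$, $|u^-|=|u^+|>0$ and $u^+\ne\pm u^-$. These data form a 4-manifold.

Let $\Xi$ be the solution of $\ddot\Xi=-\Xi/|\Xi|^3$ with pericentre at time $0$ and asymptotic velocities $u^\pm$. For $\mu>0$, let $\xi_\mu$ solve (2) with
$$\xi_\mu(t_0)=\mu\Xi(0),\qquad\dot\xi_\mu(t_0)=\dot\Xi(0).$$
Let $\xi_0$ be the broken solution of $\ddot\xi=f(\xi,t,0,G)$ with $\xi_0(t_0)=0$ and $\dot\xi_0(t_0\pm0)=u^\pm$.

**Lemma 1.** *For a compact set of data there is $\delta>0$ such that the following hold uniformly as $\mu\to0$.*

1. *$\xi_\mu\to\xi_0$ on $[t_0-\delta,t_0+\delta]$. The Cauchy data at $t_0\pm\delta$ converge in $C^1$ as functions of $(\mathbf d,G)$. So does the integral over this interval of any smooth function of $(\xi_\mu,t,\mu,G)$.*
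2. *On this interval, $|\xi_\mu(t)|$ is comparable to $\mu+|t-t_0|$. The total change of $\arg\xi_\mu$ differs from that of $\arg\Xi$ by less than $1$.*
3. *$\mu^{-1}\xi_\mu(t_0+\mu t)\to\Xi(t)$ locally uniformly in $t$.*

*Proof.* Part 3 follows by rescaling and continuous dependence. For the other parts it suffices to treat $t\ge t_0$. Put
$$\xi=z^2,\qquad w^2=|\dot\xi|^2-\frac{2\mu}{|\xi|},\qquad t=t_0+\int_0^s\frac{2|z|^2}{w}\,ds.$$
With $'=d/ds$ and $\zeta=z'$ we have $w\zeta=\bar z\dot\xi$. Differentiating this identity and the definition of $w$ gives
$$z'=\zeta,\quad \zeta'=z+\frac2{w^2}\bigl(|z|^2\bar zf-\langle f,z\zeta\rangle\zeta\bigr),\quad w'=\frac2w\langle f,z\zeta\rangle,\quad t'=\frac{2|z|^2}w. \tag{3}$$
The function $w^2(|\zeta|^2-|z|^2)$ is a first integral of (3). Solutions on its level $2\mu$ solve (2) wherever $z\neq0$.

The case $f=0$ shows that $\Xi=(z_+^0e^s+z_-^0e^{-s})^2$, with $z^0_\pm$ locally smooth in $\mathbf d$. The hyperbola is unbounded and collision-free, so $|z_+^0+\kappa z_-^0|$ is bounded below for $0\le\kappa\le1$.

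Set
$$\sigma=\sqrt\mu\,e^s,\qquad z=\sigma(z_++z_-),\qquad\zeta=\sigma(z_+-z_-),\qquad Y=(z_+,w,t).$$
Then (3) becomes
$$\frac{dY}{d\sigma}=\sigma\Psi,\qquad \frac{d(\sigma^2z_-)}{d\sigma}=\sigma^3\Psi_-,$$
where $\Psi,\Psi_-$ are smooth in $(\sigma,Y,z_-,\mu,G)$. An integral as in part 1 can be included as another component of $Y$.

Write $z_-=\mu\sigma^{-2}z_-^0+\tilde z$ and $Y^0=(z^0_+,|u^+|,t_0)$. We obtain equations on a fixed interval $[0,\sigma_0]$:
$$Y(\sigma)=Y^0+\int_0^\sigma\mathbf 1_{\rho>\sqrt\mu}\,\rho\Psi\,d\rho,\qquad \tilde z(\sigma)=\sigma^{-2}\int_0^\sigma\mathbf 1_{\rho>\sqrt\mu}\,\rho^3\Psi_-\,d\rho. \tag{4}$$
These equations also make sense at $\mu=0$. For small $\sigma_0$, their right side is a contraction on a ball of continuous functions about $(Y^0,0)$, with constant $O(\sigma_0^2)$.

The operator and its first derivatives in $(Y,\tilde z,\mathbf d,G)$ differ from those at $\mu=0$ by
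$$O\Bigl(\mu+\int_{\sqrt\mu}^{\sigma_0}\frac\mu\rho\,d\rho\Bigr)=O(\mu|\log\mu|).$$
Hence the fixed points converge, together with their derivatives in $(\mathbf d,G)$.

At $\mu=0$ the first integral vanishes, and $(t,\xi,\dot\xi)\to(t_0,0,u^+)$ as $\sigma\to0$. The limit is therefore $\xi_0$. Finally,
$$z/\sigma=z_+^0+\mu\sigma^{-2}z_-^0+O(\sigma_0^2),$$
so $dt/d\sigma$ is comparable to $\sigma$. This gives part 2. It also allows us to pass from fixed $\sigma$ to fixed time in part 1. ∎

## 3. Visits and chains

In Sections 3–6 we take $G=0$. For $\mu=0$, a comet follows Kepler arcs about the origin, joined at encounters with the planet. Let $E=\frac12|\dot x|^2-1/|x|$ be its energy and $T(E)=2\pi(-2E)^{-3/2}$ the Kepler period. The condition $|u^-|=|u^+|$ says that $E-\dot r\operatorname{Re}\dot x$ is conserved at an encounter.

For small $s>0$ put
$$p=-\dot r(s)=s/4+O(s^3),\qquad c=\sqrt{2/r(s)}=\sqrt{1+p^2}.$$

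Let $\ell\in\{1,2\}$ and let $k$ be a large integer. A *visit of type* $\nu=(\ell,k)$ is the following motion.

- The comet arrives along the positive real axis with zero energy and meets the planet at time $s$.
- It leaves with velocity $iv$, $v>0$, and makes $\ell$ revolutions on an ellipse.
- It meets the planet again at time $2\pi k-s$ and departs along the positive real axis with zero energy.

The conditions for such a motion are
$$E=-pc,\qquad v^2=c^2-2pc,\qquad \ell\,T(-pc)+2s=2\pi k. \tag{5}$$
As $s\downarrow0$, the left side of the last equation tends to $+\infty$ and has negative derivative. Thus each large $k$ gives a simple small root, and $p\to0$ as $k\to\infty$. The relative velocities at the two encounters are
$$(u^-,u^+)=\bigl(-(c-p),\ p+iv\bigr),\qquad (u^-,u^+)=\bigl(-p+iv,\ c-p\bigr). \tag{6}$$

We call these visits *forward*. The time reverse $\bar\nu$ of a visit is also its complex conjugate.

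**Visits are nondegenerate.** Take as unknowns the encounter times $t_1,t_2$ and the velocities $v_1,v_2\in\mathbb C$ at the ends of the elliptic arc. They determine the energies $E_{\rm in},E_{\rm out}$ of the two radial motions. The six real equations are
$$r(t_1)=r(t_2),\qquad v_1=v_2,\qquad t_2-t_1=\ell T(E),\qquad E_{\rm in}=E_{\rm out}=0. \tag{7}$$
Since $p\ne0$, the first gives $t_2=2\pi k-t_1$. The last two then become $E\pm p\operatorname{Re}v_1=-pc$. Hence $\operatorname{Re}v_1=0$, and we are left with (5). Every elimination is regular, so the Jacobian of (7) is invertible.

Fix a finite set of types, closed under reversal. A *schedule* is a bi-infinite sequence of visits of these types. A visit $(\ell,k)$ or its reverse occupies a slot of $k$ periods with endpoints in $2\pi\mathbb Z$. The gaps between consecutive slots are between $2L$ and $6nL$ periods long.

Given encounter data $(\mathbf d_i)$, two for each visit, fix a time $t_i^*$ inside each intervening arc, away from its ends. Let $\mathcal F_\mu(\mathbf d)_i\in\mathbb R^4$ be the difference at $t_i^*$ between the Cauchy data of the solutions defined by $\mathbf d_i$ and $\mathbf d_{i+1}$. For $\mu>0$, zeros of $\mathcal F_\mu$ are solutions of (1).

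**Lemma 2.** *For large $L$, every schedule has a zero $\mathbf d^0$ of $\mathcal F_0$ whose arcs between visits lie on the positive real axis. Its data tend to (5)–(6) as $L\to\infty$, uniformly in the schedule.*

*For fixed $L$ and small $\mu$, the map $\mathcal F_\mu$ has a unique zero $\mathbf d^\mu$ in a fixed small $\ell^\infty$-ball about $\mathbf d^0$. Uniformly in the schedule, $\mathbf d^\mu\to\mathbf d^0$ and $D\mathcal F_\mu(\mathbf d^\mu)^{-1}$ is bounded. These zeros continue to small $G$, and their $G$-derivatives also converge.*

*Proof.* The energy $\mathcal E(t,t')$ of the outer radial arc from $r(t)$ at time $t$ to $r(t')$ at time $t'$ is determined by
$$t'-t=T(\mathcal E)-\int_0^{r(t)}\frac{dy}{\sqrt{2\mathcal E+2/y}}-\int_0^{r(t')}\frac{dy}{\sqrt{2\mathcal E+2/y}}.$$
The integrals are smooth near $\mathcal E=0$, whereas $T,T'\to\infty$ there. So $\mathcal E\to0$ in $C^1$ as $L\to\infty$.

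The required chain solves (7) for each visit, with the two zeros replaced by the values of $\mathcal E$ on the adjacent radial arcs. This is a $C^1$-small perturbation of an uncoupled nondegenerate system in $\ell^\infty$. It therefore has a locally unique solution, with uniformly invertible linearization.

We next check that the full derivative $D\mathcal F_0$ is invertible. Each visit has eight unknowns: the six above, and the directions of the relative velocities on the two radial arcs.

On an elliptic arc, the time, place and velocity of a crossing of the positive real axis are coordinates on the space of Kepler solutions. In these coordinates, the matching conditions are the first four real equations of (7).

On a radial arc, the linearized matching conditions split into real and imaginary parts. The real part is equivalent to the linearization of $E_{\rm out}=E_{\rm in}=\mathcal E$. The imaginary part involves only the two directions, which occur in no other linearized equation. It compares two transverse Jacobi fields, one vanishing at each end of the arc. The transverse Jacobi fields along a radial solution $x$ are
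$$x(\alpha_0+\alpha_1\dot x),\qquad\alpha_0,\alpha_1\in\mathbb R. \tag{8}$$
Since $\dot x$ is strictly decreasing, no nonzero field vanishes twice. So this $2\times2$ block is invertible. For fixed $L$, the bounds are uniform by compactness.

The open arcs avoid the primaries. A radial arc stays to the right of the planet. An ellipse meets the positive axis at just one point, close to $r(s)$. For $\ell=2$, the intermediate crossing occurs near time $\pi k$, when the planet is near $0$ or $2$. Both values differ from $r(s)$.

Lemma 1 now gives $\mathcal F_\mu\to\mathcal F_0$ in $C^1$, including the parameter $G$. The implicit function theorem completes the proof. ∎

By uniqueness, these solutions respect time shifts by periods and time reversal. They also depend continuously on the schedule, in the topology of agreement on long time intervals. Indeed, any pointwise limit of zeros is a zero in the uniqueness ball of the limiting schedule.

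## 4. Lanes

For $\mu=0$, all waiting comets lie on the same ray. We now show that they separate at order $\mu$.

A Kepler hyperbola with asymptotic speed $w$ and deflection angle $\chi$ has impact parameter $w^{-2}\cot(\chi/2)$. Both hyperbolas in (6) turn clockwise, with $w=c-p$ and $\cos\chi=-p/w$. Their impact parameter divided by $r(s)$ is
$$b_\nu=\frac{\sqrt{1-2p/c}}{2(1-p/c)^2}=\frac12+\frac p2+O(p^2).$$
In a forward visit, the incoming radial asymptote lies below the axis and the outgoing one lies above it. Put $b_{\bar\nu}=-b_\nu$ and $c_{\bar\nu}=c_\nu$.

Consider a radial arc $x^0$ of the chain $\mathbf d^0$, running from a visit $\nu$ to a visit $\nu'$. Let $\Theta_0,\Theta_1$ be the signed heights of the corresponding asymptotes at its two ends, divided by the values of $r$ there. Then
$$\Theta_0\to b_\nu,\qquad\Theta_1\to-b_{\nu'}\qquad(L\to\infty).$$
Let $\Theta(t)$ be the affine function of $\dot x^0(t)$ with these end values.

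**Lemma 3.** *Fix $L$, and let $x$ be the solution of Lemma 2. As $\mu\to0$,*
$$\frac{\arg x}\mu\to\Theta,\qquad \frac{x\times\dot x}\mu\to\frac{\Theta_1-\Theta_0}{\dot x^0_{\rm start}-\dot x^0_{\rm end}}.$$
*The convergence is uniform in the schedule, at times bounded away from the ends of the arc.*

*Proof.* Put $\theta=\arg x$, and let $d_1,d_2$ be the distances to the sun and planet. Equation (1) gives
$$\frac d{dt}\bigl(|x|^2\dot\theta\bigr)=-\mu(1-\mu)\,r|x|\,(d_2^{-3}-d_1^{-3})\sin\theta. \tag{9}$$
Let $t_0,t_1$ be the encounter times, and let $\Delta(t)$ be the distance from $t$ to $\{t_0,t_1\}$. By Lemma 1(2), the right side of (9) has absolute value at most $C\mu|\theta|\Delta^{-3}$.

For large $\rho$, work on $[t_0+\rho\mu,\,t_1-\rho\mu]$. Let $\hat\theta$ be the affine function of $\int dt/|x|^2$ that agrees with $\theta$ at the endpoints. The Dirichlet Green function of $\frac d{dt}|x|^2\frac d{dt}$, with source at $t'$, is bounded by $C\Delta(t')$. Hence
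$$\sup|\theta-\hat\theta|\le C\mu\sup|\theta|\int\Delta^{-2}dt\le\frac{C'}\rho\sup|\theta|.$$

By Lemma 1(3), the endpoint values of $\theta/\mu$ tend to $\Theta_0,\Theta_1$ when first $\mu\to0$ and then $\rho\to\infty$. Also, $\int dt/|x|^2$ converges to $-\dot x^0$ plus a constant. This proves the first limit.

Away from the ends, (9) now shows that $x\times\dot x=|x|^2\dot\theta$ varies by $O(\mu^2)$. Integrating $\dot\theta$ gives the second limit. ∎

As $L\to\infty$, the value of $\Theta$ at $\dot x^0=0$ tends to the *lane*
$$\lambda(\nu,\nu')=\frac{c_{\nu'}b_\nu-c_\nu b_{\nu'}}{c_\nu+c_{\nu'}}.$$
Time reversal preserves lanes. Also $\lambda(\nu',\nu)=-\lambda(\nu,\nu')$ and $\lambda(\nu,\bar\nu)=b_\nu$.

## 5. Itineraries for n comets

**Types.** Choose *marked* types $M_i=(1,k_i)$, $1\le i\le n$, with parameters $0<p_1<\dots<p_n\le p_*$. Write $b_i,c_i$ for their constants. For small $p_*$, the numbers
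$$\Lambda_i=\frac{b_i-c_i/2}{1+c_i}=\frac{p_i}4+O(p_i^2)$$
satisfy $0<\Lambda_1<\dots<\Lambda_n<b_1<\dots<b_n$.

Choose $4n$ disjoint closed intervals of equal length: $I_{\pm i}$ centred at $\pm\Lambda_i$, and $I'_{\pm i}$ centred at $\pm b_i$.

The three *neutral* types are
$$(1,k),\qquad(2,k),\qquad(2,2k),\qquad k\text{ odd}.$$
For a neutral $\nu$ we have $\lambda(M_i,\nu)\to\Lambda_i$ as $k\to\infty$. Fix $k$ so large that these lanes are interior to $I_i$ and that the neutral types have $p\le p_*$.

**Rounds.** The comets carry distinct tags $1,\dots,n$. A *round* $(\epsilon;\nu_1,\dots,\nu_n;\omega)$, with $\epsilon\in\{0,1\}$ and $\omega$ a permutation, consists of these steps.

1. Wait $\epsilon$ periods.
2. For $i=1,\dots,n$ in turn: wait $L$ periods, let the comet tagged $i$ make a visit $\nu_i$, and wait $L$ periods.
3. Replace each tag $i$ by $\omega(i)$.

The *marked round* is $\mathsf M=(0;M_1,\dots,M_n;\mathrm{id})$. A *neutral round* $\mathsf N$ is any round whose types are all neutral. Fix one neutral round $\mathsf N_0$ with $\omega=\mathrm{id}$. Writing a bar for time reversal, put
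$$\mathsf P=\mathsf M(\mathsf N_0\mathsf M)^h,\qquad \mathsf B(\mathsf N,\mathsf N')=\mathsf P\mathsf N\mathsf P\ \overline{\mathsf P\mathsf N'\mathsf P}.$$

An *itinerary* is a bi-infinite concatenation of the blocks $\mathsf B(\mathsf N,\mathsf N')$, together with a time origin and an initial assignment of tags. For fixed $h$, the itineraries form a compact shift-invariant set.

An itinerary gives each comet a schedule, and hence a solution $x_j$ of (1). The junctions between forward and reversed rounds are *mirror times*. A radial arc containing a mirror time is a *mirror arc*. The other radial arcs are *ordinary*.

In the forward parts, an ordinary arc after $M_i$ has its lane in $I_i$, and one before $M_i$ has its lane in $I_{-i}$. The reversed parts use the same lanes in reverse order. Mirror arcs have lanes in $I'_{\pm i}$. Two comets never use the same interval at the same time.

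**Lemma 4.** *For suitable $R$, large $L$ and small $\mu$, at most one comet lies in the disc $|x|\le R$ at any time. A comet with $|x|\ge R$ satisfies $\arg x\in\mu I$, where $I$ is the interval containing its lane. In particular, the comets do not collide.*

*Proof.* Take $R$ so large that all the ellipses lie in $|x|<R-1$. On the part $x^0\ge R-1$ of a radial arc we have $|\dot x^0|\le\sqrt{2/(R-1)}$. After enlarging $R$, the function $\Theta$ is therefore interior to $I$ there, for all large $L$.

The time spent in $|x|\le R+1$ before and after a visit is bounded independently of $L$. Visits are at least $2L$ periods apart. Now apply Lemmas 2 and 3. ∎

Write $\varepsilon_j=m_{j+2}$ and $|\varepsilon|=\max_j\varepsilon_j$, and put
$$J_c=\sum_j\varepsilon_j\,x_j\times\dot x_j.$$

**Lemma 5.** *For small $\mu$ and then large $h$, there is $\gamma>0$ such that $|J_c|\ge\gamma|\varepsilon|$ at all times in $\pi+2\pi\mathbb Z$. This holds for all itineraries and all mass ratios bounded by $K$. The sign of $J_c$ at these times is as follows.*

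1. *During a forward visit it is positive. During a reversed visit it is negative.*
2. *If no visit is in progress and some comet is on an ordinary arc, it is negative in forward rounds and positive in reversed rounds.*
3. *If all comets are on mirror arcs, it depends only on the kind of junction and on the side of the mirror time. It is opposite on the two sides.*

*Proof.* A visiting comet has angular momentum close to $\pm r(s)v$, while the others have angular momentum $O(\mu)$. This proves case 1.

By Lemma 3, the angular momentum on an ordinary arc has magnitude comparable to $\mu$. Its sign is the one stated in case 2.

For mirror arcs, first take $h=\infty$. That is, consider the two sequences
$$\cdots\mathsf M\mathsf N_0\mathsf M\mid\bar{\mathsf M}\bar{\mathsf N}_0\bar{\mathsf M}\cdots,\qquad \cdots\bar{\mathsf M}\bar{\mathsf N}_0\bar{\mathsf M}\mid\mathsf M\mathsf N_0\mathsf M\cdots,$$
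with the mirror time at $0$. Each comet has a symmetric schedule, so $x_j(-t)=x_j(t)$ by uniqueness. Thus $\dot x_j(0)=0$.

Away from the ends of its mirror arc, $\arg x_j$ is of order $\mu$. It is positive for every $j$ in the first sequence and negative for every $j$ in the second. Moreover, $d_2<d_1$ there. Integrating (9) from $0$ shows that $x_j\times\dot x_j$ is $O(\mu^2)$, is nonzero for $t\ne0$, and has the sign of $-t\arg x_j$.

Now fix $\mu$ small. Only finitely many times in $\pi+2\pi\mathbb Z$ lie on these arcs. By continuity in the schedule, the same signs and bounds hold at those times, at every mirror of every itinerary, once $h$ is large.

In case 3 all terms of $J_c$ have the same sign. In case 2 the ordinary arcs dominate the mirror arcs. ∎

## 6. The braid of an itinerary

Replace each collision of the primaries by a small full turn, counterclockwise if $J_c<0$ and clockwise if $J_c>0$. We call the resulting collision-free path the *resolved motion*. Section 7 shows that true solutions make exactly these turns.

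By Lemma 4, we may contract each sector $\{|x|\ge R,\ \arg x\in\mu I\}$ to a *parking point* on $|x|=R$ without changing the braid. Let $P_{\pm i}$ be the point corresponding to $I_{\pm i}$.

A visiting comet then travels from its parking point to the point $3\in\mathbb C$, performs a loop $V_\nu$ together with the primaries, and travels to its new parking point.

We multiply paths from left to right and use three counterclockwise loops:

- $A$ is a full turn of the primaries.
- $a$ takes the comet from $3$ along the real axis, around the planet, and back.
- $D$ takes the comet around the circle $|x|=3$.

The loops $A$ and $D$ commute.

**Lemma 6.** *For the neutral types,*
$$V_{(1,k)}=a^{-1}DA^{-k}a^{-1},\qquad V_{(2,k)}=a^{-1}D^2A^{-k}a^{-1},$$
$$V_{(2,2k)}=a^{-1}DA^{-k}a^{-1}DA^{-k}a^{-1}.$$

*Proof.* Let $\alpha=\arg(p+iv)\in(0,\pi/2)$. Along the first hyperbola in (6), $\arg\Xi$ decreases from $0$ to $\alpha-2\pi$. Along the second, it decreases from $-\alpha$ to $-2\pi$. By Lemma 1(2), each encounter differs by $a^{-1}$ from the direct passage on the right of the planet.

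Each revolution outside the segment joining the primaries contributes $D$. Each collision of the primaries during the visit contributes $A^{-1}$, by Lemma 5.

For type $(2,k)$, with $k$ odd, the intermediate crossing of the positive axis occurs when the planet is near $0$. The comet passes to its right.

For type $(2,2k)$, this crossing occurs when the planet is near $2>r(s)$. The comet passes upward between the primaries, which contributes one more $a^{-1}$. ∎

Let $[\mathsf N]$ be the class of the resolved motion during a neutral round. It starts with the comets at $P_1,\dots,P_n$ and ends with them at $P_{-1},\dots,P_{-n}$, in some order.

By Lemmas 4 and 5, the class of the resolved motion in each half of a block is independent of the rest of the itinerary. Reversing that half inverts the class. The two middle copies of $\mathsf P$ therefore cancel, and the class of $\mathsf B(\mathsf N,\mathsf N')$ is
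$$g\,[\mathsf N][\mathsf N']^{-1}g^{-1}. \tag{10}$$
Here $g$ is the class of the first $\mathsf P$. It is the same for all blocks and preserves tags.

**Lemma 7.** *The elements $[\mathsf N][\mathsf N']^{-1}$ generate the group of all braids whose permutation fixes the sun and the planet.*

*Proof.* Let $\Gamma$ be the group they generate. Let $a_i,D_i,V_{\nu,i}$ be the loops above, joined to $P_i$ by the segment $[P_i,3]$. Let $S_i$ move a comet along the chord from $P_i$ to $P_{-\omega(i)}$. By Lemma 5, each waiting period of a neutral round contributes $A$. Hence
$$[\mathsf N]=A^\epsilon U_1S_1\cdots U_nS_n,\qquad U_i=A^LV_{\nu_i,i}A^L.$$

The chord of $S_i$ misses the disc $|x|\le3$ and the segments $[P_j,3]$ with $j>i$. We may therefore postpone all the transfers:
$$[\mathsf N]=A^\epsilon U_1\cdots U_nS_\omega,\qquad S_\omega=S_1\cdots S_n.$$

Changing only $\epsilon$ gives $A\in\Gamma$.

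Suppose that $a_j,D_j\in\Gamma$ for all $j<i$. Changing only $\nu_i$ then gives $V_{\nu,i}V_{\nu',i}^{-1}\in\Gamma$ for all neutral $\nu,\nu'$. By Lemma 6,
$$V_{(2,2k)}V_{(1,k)}^{-1}=a^{-1}DA^{-k},\qquad V_{(2,k)}V_{(1,k)}^{-1}=a^{-1}Da.$$
So $\Gamma$ contains $a_i^{-1}D_i$, then $a_i$, and then $D_i$. By induction it contains all the $U_i$. Consequently it contains every $S_\omega S_{\omega'}^{-1}$.

For $\omega_0(i)=n+1-i$, the path $S_{\omega_0}$ slides the comets along the circle without changing their order. If the destinations of $i$ and $i+1$ are exchanged, exactly one overtaking occurs: comet $i+1$ passes comet $i$ on the inside. Thus $\Gamma$ contains the half twist exchanging $P_i$ and $P_{i+1}$.

The elements $A,a_1,D_1$ generate the pure braid group of the sun, the planet and the first comet. Together with the half twists, they give all of Artin's generators of the pure braid group on $N$ strands, and all permutations of the comets. ∎

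The generating set in Lemma 7 is closed under inversion. By (10), every braid $\beta$ in the theorem is therefore traced, up to free homotopy, by the resolved motion of a finite word $\mathsf w$ in the blocks.

## 7. Positive comet masses: proof of (a)

Fix $\mu$ and $h$. By compactness, the restricted motions of all itineraries are uniformly bounded. Each comet stays a uniform positive distance from every other body.

**The return map.** In the full problem put $Q=q_2-q_1$, and let $x_j$ be the position of the $j$th comet relative to the barycentre of the primaries. Then
$$\ddot Q=-\frac Q{|Q|^3}+\Phi,\qquad\Phi=\sum_j\varepsilon_jF(x_j,Q),$$
$$F(x,Q)=\frac{x-(1-\mu)Q}{|x-(1-\mu)Q|^3}-\frac{x+\mu Q}{|x+\mu Q|^3}.$$
Each $x_j$ satisfies (1), with $Q$ in place of $Q_G$, up to a smooth term $O(|\varepsilon|)$.

With $E_Q=\frac12|\dot Q|^2-1/|Q|$, the total energy and angular momentum are
$$H=\mu(1-\mu)E_Q+O(|\varepsilon|),\qquad J=\mu(1-\mu)\,Q\times\dot Q+J_c+O(|\varepsilon|^2). \tag{11}$$
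The remainders are smooth functions of $(Q,x,\dot x,\varepsilon)$, also near $Q=0$.

Put $Q=Z^2$ and $dt=|Z|^2d\tau$. The equations for the primaries become
$$Z''=\tfrac12E_QZ+\tfrac12|Z|^2\bar Z\Phi,\qquad E_Q'=2\langle\Phi,ZZ'\rangle.$$
The whole system is now smooth through $Z=0$.

Fix $H=-\mu(1-\mu)/2$ and $J=\mu(1-\mu)G$. Take the section at the apocentre of $Q$, and rotate so that $Q>0$ there. By (11) and the implicit function theorem, $y=(x_j,\dot x_j)_j$ determines $Q\approx2$ and $\dot Q\in i\mathbb R$.

We obtain a return map $\mathcal P_{\varepsilon,G}(y)$ and a small rotation angle for each return. Both are smooth in $(y,\varepsilon,G)$. For $\varepsilon=0$, the angle is zero and the map is the product of $n$ period maps of (1).

**Persistence.** Let $(y_l^0)_{l\in\mathbb Z}$ be the restricted orbit of an itinerary. We claim that the operator
$$(\delta y_l)\longmapsto\bigl(\delta y_{l+1}-D\mathcal P_{0,0}(y_l^0)\,\delta y_l\bigr) \tag{12}$$
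has a uniformly bounded inverse on $\ell^\infty$. It suffices to consider one comet.

For fixed $\mu>0$, encounter data are local coordinates on the space of solutions. Indeed, the pericentre section $\langle\xi,\dot\xi\rangle=0$ is transverse, and $(u^-,u^+)$ parametrize the pericentre states. In these coordinates, $D\mathcal F_\mu$ sends a bounded piecewise solution of the variational equation to its jumps at the times $t_i^*$.

The operator (12) does the same with jumps at the times $2\pi\mathbb Z$. The gaps between the $t_i^*$ are bounded, so the linearized flow carries any jump to the next $t_i^*$ at bounded cost. Hence (12) has a bounded right inverse, by Lemma 2. Both kernels consist of the bounded unbroken solutions, so both are zero. This proves the claim.

For small $(\varepsilon,G)$, the implicit function theorem now gives a unique orbit of $\mathcal P_{\varepsilon,G}$ uniformly close to $(y^0_l)$. The smallness is independent of the itinerary. The orbit depends smoothly on $(\varepsilon,G)$ and continuously on the itinerary.

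**Absence of collisions.** The comets still avoid all other bodies. During each return, $Z$ is $C^1$-close to $\sqrt2\cos(\tau/2)$, $0\le\tau\le2\pi$. It can therefore vanish only near $\tau=\pi$.

Take $\varepsilon$ small and $|J|\le J_0:=\gamma|\varepsilon|/4$. By Lemma 5 and (11), on a fixed neighbourhood of $\tau=\pi$ the quantity
$$2Z\times Z'=Q\times\dot Q$$
is nonzero and has the sign of $-J_c$. So $Z$ misses the origin and makes a half turn in that sense. Thus $Q$ makes precisely the full turn prescribed in Section 6.

After the small rotations are undone, the solution traces the braid of the resolved motion.

Finally, repeat the word $\mathsf w$ periodically. Shifting this itinerary by one word permutes the comets by the permutation of $\beta$, which preserves the masses. By uniqueness, the solution is periodic up to this permutation and a rotation. Its angle $\vartheta$ is the sum of the angles of the individual returns. This proves (a). ∎

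## 8. Removing the rotation: proof of (b)

We adjust $G$ to make $\vartheta=0$. For this we need a word with trivial braid whose rotation angle changes sign with $G$.

Put $\psi=\partial_GQ_G$, with the derivative taken at fixed $t$. For an encounter of the chain $\mathbf d^0$, continued in $G$, define
$$\kappa(G)=\langle u^+-u^-,\psi(t_0)\rangle.$$

**Lemma 8.** *At an encounter belonging to a visit with parameter $p$,*
$$\kappa'(0)=-2p+O(pp_*)+o(1)\qquad(L\to\infty).$$
*The implied constant is absolute. Hence, for small $p_*$ and large $L$, all the numbers $\kappa'(0)$ are negative and bounded away from zero.*

*Proof.* Let $\eta=\sin\tau=-r\dot r$. The formula for $Q_G$ gives
$$Q_G=r+iG\eta+O(G^2),\qquad\psi=i\eta-G(3-r)+O(G^2).$$
At time $s$ we have
$$\eta=rp,\qquad\dot\eta=\tfrac12+O(p^2),\qquad3-r=1+O(p^2),\qquad\tfrac d{ds}(pc)=\tfrac14+O(p^2).$$

Write $\delta$ for $d/dG$ at $0$. The first variation of $Q_G$ is imaginary. It therefore does not enter the real linearized matching equations on the radial arcs.

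The imaginary variation of a radial arc is a Jacobi field $\chi$ of the form (8). Its boundary values satisfy $\chi/x^0=\eta/r=O(p_*)$. Hence $\dot\chi=O(p_*)$ at both ends.

As $L\to\infty$, the remaining linear equations decouple into those of single visits with $E_{\rm in}=E_{\rm out}=0$. Each of these has a unique solution, by the nondegeneracy of (7). That solution is therefore symmetric under $x(t)\mapsto\overline{x(2\pi k-t)}$.

Consider the first encounter of a forward visit, to first order in $G$. By symmetry, the pericentre of the ellipse is real. The encounter takes place at $r+iG\eta$, a time $G\eta/v$ after pericentre. Thus, with $v^2=c^2+2E$,
$$u^+=p-\frac{G\eta}{vr^2}+i(v-G\dot\eta).$$
The condition $|u^+|=c-p$ and the flight time give
$$E+pc=G\Bigl(v\dot\eta+\frac{p\eta}{vr^2}\Bigr),\qquad\ell T(E)=2\pi k-2s+\frac{2G\eta}v.$$
Since $T'(E)$ is comparable to $p^{-5/2}$, differentiation yields
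$$\delta E=O(p^{5/2}),\qquad\delta s=2v+O(p^2),\qquad\delta v=O(p).$$

At $G=0$ the velocity jump is $c+iv$. Its imaginary part has derivative $\delta v-\dot\chi$. Therefore, in the limit $L\to\infty$,
$$\begin{aligned}\kappa'(0)&=-c(3-r)+v\dot\eta\,\delta s+\eta(\delta v-\dot\chi)\\&=-1+v^2+O(pp_*)\\&=-2p+O(pp_*),\end{aligned}$$
where the last step uses (5).

The symmetry gives the same estimate at the second encounter. For a reversed visit, complex conjugation replaces $\kappa(G)$ by $-\kappa(-G)$, which has the same derivative at $0$. ∎

Let $\mathsf w_0=\mathsf B(\mathsf N_0,\mathsf N_0)$. Its braid is trivial by (10). Let $\vartheta_0(\varepsilon,G)$ be the rotation angle of the corresponding periodic orbit of $\mathcal P_{\varepsilon,G}$. This function is smooth, and $\vartheta_0(0,G)=0$.

**Lemma 9.** *For small positive $\varepsilon_j$, we have $\vartheta_0(\varepsilon,0)=0$ and $\partial_G\vartheta_0(\varepsilon,0)<0$.*

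*Proof.* The itinerary is symmetric about each mirror time. For $G=0$, uniqueness shows that all $\dot x_j$ vanish at the corresponding sections. Then $\dot Q=0$ there by (11). The solution retraces its path, so $\vartheta_0(\varepsilon,0)=0$.

In Delaunay variables, the apsidal angle of $Q$ is conjugate to its angular momentum. Hamilton's equation for this angle gives
$$\partial_{\varepsilon_j}\vartheta_0(0,G)=-\int\langle F(x_j,Q_G),\psi\rangle\,dt, \tag{13}$$
where the integral is over the word $\mathsf w_0$. This holds for $G\ne0$. It extends smoothly to $G=0$, because $\psi\,dt/d\tau$ is smooth in $(\tau,G)$.

Multiply (13) by $\mu$. Outside the encounter intervals of Lemma 1, each arc contributes $O(\mu)$, together with its $G$-derivative.

On an encounter interval, equation (2) gives $-\mu F=\ddot\xi-f+\mu f_1$, with $f_1$ smooth. After two integrations by parts, the contribution of this interval is
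$$\bigl[\langle\dot\xi,\psi\rangle-\langle\xi,\dot\psi\rangle\bigr]+\int\bigl(\langle\xi,\ddot\psi\rangle-\langle f-\mu f_1,\psi\rangle\bigr)dt.$$
By Lemmas 1 and 2, this expression and its $G$-derivative converge to those for the broken path $\xi_0$. For $\xi_0$, the expression equals $\kappa(G)$. Consequently
$$\mu\,\partial_G\partial_{\varepsilon_j}\vartheta_0(0,0)=\sum_{\text{encounters of comet }j}\bigl(\kappa'(0)+o(1)\bigr)\qquad(\mu\to0).$$

The error in each summand is uniform in the schedule, and in particular independent of $h$. By Lemma 8, the sum is negative for small $\mu$. Taylor expansion in $\varepsilon$ completes the proof. ∎

Now fix the masses. By Lemma 9, there is $G_1>0$ with $\mu(1-\mu)G_1\le J_0$ and
$$\vartheta_0(\varepsilon,-G_1)>0>\vartheta_0(\varepsilon,G_1).$$

Let $\mathsf w$ be a word for $\beta$. For every $l\ge1$, the word $\mathsf w_0^{\,l}\mathsf w$ also gives $\beta$. Let $\vartheta_l(G)$ be the rotation angle of its solution.

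The angle of a single return is a uniformly continuous function of the itinerary. Hence
$$\vartheta_l(\pm G_1)/l\longrightarrow\vartheta_0(\varepsilon,\pm G_1)\qquad(l\to\infty).$$
For large $l$, the continuous function $\vartheta_l$ therefore has a zero in $(-G_1,G_1)$. By Section 7, the corresponding solution is collision-free and realizes $\beta$. This proves (b).

Finally, with $h$ fixed, $\mu$ may be treated in Section 7 as one more smooth parameter near its chosen value. The strict inequalities used in Sections 7 and 8 persist. So $\varepsilon_0$ can be taken locally constant in $\mu$, as claimed in the introduction. ∎
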